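\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{quotthm}{Quotient Theorem}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\newcommand{\bv}[1]{\|#1\|}
\newcommand{\0}{\mathbf 0}
\newcommand{\1}{\mathbf 1}
\newcommand{\res}{\upharpoonright}

\title[Quotients of Maharam algebras]{Quotients of Maharam algebras, random reals, and counterexamples to a problem of von Neumann}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Boolean algebra, Maharam submeasure, weak distributivity, random real, real-valued measurable cardinal}

\begin{document}

\begin{abstract}
Let (VN) be the statement that every weakly distributive complete $ccc$ Boolean algebra is a Maharam algebra.
\begin{enumerate}
\item[1.] Every atomless Maharam algebra, in particular the algebra for one random real, adds a countably generated counterexample to (VN).
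\item[2.] The quotient of the Fubini product of two atomless Maharam algebras over its second factor is forced to be a Maharam algebra if and only if both factors are measure algebras.
\item[3.] If the continuum is real-valued measurable then (VN) is false.
\end{enumerate}
We include a short construction of a Maharam algebra that is not a measure algebra.
\end{abstract}

\maketitle

\section{Introduction}

We study the effect of forcing on von Neumann's problem. In Problem 163 of the Scottish Book \cite{Sc}, von Neumann asked whether the countable chain condition and weak distributivity characterize measure algebras among complete Boolean algebras. Maharam \cite{M} split this into two questions.

The first is whether every Maharam algebra is a measure algebra. Talagrand \cite{Ta} answered it negatively in ZFC.

The second is whether the following statement is true.
\begin{itemize}
\item[(VN)] Every weakly distributive complete $ccc$ Boolean algebra is a Maharam algebra.
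\end{itemize}
Balcar, Jech and Paz\'ak \cite{BJP} and Veli\v ckovi\'c \cite{V} derived (VN) from the P-ideal dichotomy of \cite{AT} and \cite{T1}, so it is consistent relative to a supercompact cardinal. It holds in ZFC for algebras with the $\sigma$-finite chain condition \cite{T2} and for Suslin forcing notions \cite{FZ}. Counterexamples have been obtained from a Suslin tree \cite{M}, from $V=L$ (see \cite[Section 5]{BJP}), from a measurable cardinal \cite{G}, and from square principles \cite{FV1}.

Shelah \cite{Sh} proved that a Cohen real adds a Suslin tree, so (VN) fails after adding a Cohen real. This route is closed for random reals: by Laver \cite{L}, they add no Suslin tree to a model of $\mathrm{MA}_{\aleph_1}$. We show that they nevertheless add a counterexample, over every ground model, and that every other atomless Maharam algebra does too.

\begin{mainthm}
Let $B$ be an atomless Maharam algebra and let $G$ be generic on $B$. In $V[G]$ there is a countably generated, weakly distributive, complete $ccc$ Boolean algebra with $\0\ne\1$ on which every Maharam submeasure is identically zero.
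\end{mainthm}

It follows that (VN) never holds both in a model and in a larger model obtained from it by weakly distributive $ccc$ forcing. The theorem also connects Maharam's two questions. In a random extension, \emph{every} atomless counterexample to the first question gives rise to a counterexample to the second.

The new algebra is a quotient. Maharam algebras are closed under two-step iteration \cite{FV2}. We take such an iteration, with $B$ as the \emph{second} step, and divide by the generic filter on $B$. The result is always weakly distributive and $ccc$, and in Section 3 we determine exactly when it is a Maharam algebra. In terms of measure theory, the question is whether a product submeasure can be disintegrated over its second factor.

The closest earlier results that we know are those of Christensen \cite{C} and of Farah and Zapletal \cite{FZ}, which show that Fubini's theorem singles out measures among Maharam submeasures. The elements used in Section 3 are finite unions of rectangles of the kind that witness a failure of Fubini's theorem. Here they have to be chosen after an arbitrary name for a submeasure on the quotient has been given. Section 4 contains the applications, and Section 5 supplies the one example that the proof needs.

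A \emph{submeasure} on a Boolean algebra is a monotone, subadditive, nonnegative real function $\mu$ with $\mu(\0)=0$. It is \emph{strictly positive} if it vanishes only at $\0$. On a complete algebra it is a \emph{Maharam submeasure} if $\mu(x_n)\to0$ whenever $x_n$ decreases to $\0$. A \emph{Maharam algebra} is a complete Boolean algebra with a strictly positive Maharam submeasure. It is a \emph{measure algebra} if the submeasure can be chosen additive.

A complete $ccc$ algebra is \emph{weakly distributive} if every function $\omega\to\omega$ in a generic extension by it is bounded by a function in the ground model. Maharam algebras are $ccc$ and weakly distributive.

Two submeasures are \emph{equivalent} if they tend to $0$ on the same sequences. For a strictly positive Maharam submeasure $\mu$,
\begin{equation}\label{BC}
\sum_n\mu(x_n)<\infty\ \Longrightarrow\ \limsup_n x_n=\0\ \Longrightarrow\ \mu(x_n)\to0 .
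\end{equation}
Hence any two strictly positive Maharam submeasures on one algebra are equivalent.

A submeasure is \emph{exhaustive} if it tends to $0$ on every disjoint sequence. It is \emph{uniformly exhaustive} if for each $\varepsilon>0$ there is a finite bound on the size of disjoint families whose members have submeasure greater than $\varepsilon$. Maharam submeasures are exhaustive. We use two known theorems; both can be found in \cite[\S\S392--393]{Fr}.
\begin{enumerate}
\item[(i)] If $\mu$ is a strictly positive exhaustive submeasure on a Boolean algebra, then the completion of the algebra in the metric $\mu(x\vartriangle y)$ is a Maharam algebra, and $\mu$ extends to a strictly positive Maharam submeasure on it.
\item[(ii)] (Kalton and Roberts \cite{KR}.) A uniformly exhaustive submeasure is equivalent to a finitely additive measure. In particular, a complete algebra with a strictly positive, uniformly exhaustive Maharam submeasure is a measure algebra.
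\end{enumerate}

Finally, an atomless Maharam algebra has, for every $\delta>0$, a finite partition of unity into elements of submeasure at most $\delta$. Indeed, such elements are dense by exhaustivity, so there is a maximal antichain of them, and the joins of its tails have submeasure tending to $0$.

\section{Products}

We first recall the Fubini product of two submeasures (cf.\ \cite[\S392]{Fr} and \cite{FV2}). Let $A$ and $B$ be Maharam algebras with strictly positive Maharam submeasures $\alpha$ and $\beta$, where $\alpha(\1)=\beta(\1)=1$.

Every element of the free product $A\otimes B$ can be written as
\[
x=\bigvee_{i=1}^N(a_i\wedge b_i),
\]
where $a_1,\dots,a_N$ is a partition of unity in $A$ and $b_i\in B$. Put
\[
[x>\varepsilon]=\bigvee\{a_i:\beta(b_i)>\varepsilon\},\qquad
\lambda(x)=\inf\{\varepsilon>0:\alpha([x>\varepsilon])\le\varepsilon\}.
\]
Neither depends on the representation of $x$. We have
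\begin{equation}\label{minmax}
\min_i\beta(b_i)\le\lambda(x)\le\max_i\beta(b_i),
\end{equation}
and $\lambda(a\wedge b)=\min(\alpha(a),\beta(b))$. In particular $\lambda$ extends both $\alpha$ and $\beta$.

\begin{lemma}\label{product}
$\lambda$ is a strictly positive exhaustive submeasure on $A\otimes B$.
\end{lemma}

\begin{proof}
Monotonicity is clear, and subadditivity follows from
\[
[x\vee y>\varepsilon+\delta]\le[x>\varepsilon]\vee[y>\delta].
\]
Every nonzero element lies above a nonzero $a\wedge b$, so $\lambda$ is strictly positive.

Suppose that the $x_n$ are disjoint and $\lambda(x_n)>\varepsilon>0$ for all $n$. Then $\alpha([x_n>\varepsilon])>\varepsilon$, so $a=\limsup_n[x_n>\varepsilon]$ is nonzero by (\ref{BC}). Every nonzero element below $a$ meets infinitely many $[x_n>\varepsilon]$. We can therefore choose $n_0<n_1<\cdots$ inductively so that all the $[x_{n_k}>\varepsilon]$ belong to one ultrafilter $U$ on $A$.

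Consider the homomorphism $A\otimes B\to B$ that is the identity on $B$ and sends the members of $U$ to $\1$. It maps the $x_{n_k}$ to disjoint elements of submeasure greater than $\varepsilon$. This contradicts the exhaustivity of $\beta$.
\end{proof}

Let $C=A\ltimes B$ be the metric completion of $A\otimes B$. It is a Maharam algebra, and we keep the letter $\lambda$ for its submeasure. Since
\[
\lambda(x_n)\to0\quad\text{iff}\quad\alpha([x_n>\varepsilon])\to0\text{ for every }\varepsilon>0,
\]
the algebra $C$ does not depend on the choice of $\alpha$ and $\beta$. Every join in $A$ or in $B$ is the join of a countable subfamily, and so is a metric limit of finite joins. Hence $A$ and $B$ are complete subalgebras of $C$.

For $G$ generic on $B$, let
\[
Q=Q(A,B)=C/G
\]
be the quotient of $C$ by the filter that $G$ generates. We use the standard facts on quotients \cite[Chapter 16]{J}:
\begin{itemize}
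\item $Q$ is a complete Boolean algebra in $V[G]$;
\item the map $x\mapsto x/G$ preserves joins and meets of sets in $V$;
\item $x=\0$ if and only if $B$ forces $x/\dot G=\0$;
\item forcing with $C$ is the same as forcing with $B*\dot Q$.
\end{itemize}

\begin{lemma}\label{wd}
In $V[G]$ the algebra $Q$ is $ccc$ and weakly distributive. If $A$ is countably generated then so is $Q$.
\end{lemma}

\begin{proof}
The iteration $B*\dot Q$ is $ccc$, so $B$ forces that $\dot Q$ is $ccc$. An extension of $V[G]$ by $Q$ is an extension of $V$ by $C$. Every function $\omega\to\omega$ in it is therefore bounded by a function in $V$, and $Q$ is weakly distributive.

By (\ref{BC}), each element of $C$ is the $\limsup$ of a sequence from $A\otimes B$ that lies in $V$. The quotient map sends $A\otimes B$ onto the image of $A$. So the image of any set of complete generators of $A$ completely generates $Q$.
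\end{proof}

\section{Quotient theorem}

The Main Theorem is a consequence of the following exact criterion.

\begin{quotthm}
Let $A$ and $B$ be atomless Maharam algebras and let $\0<b\in B$. The following are equivalent.
\begin{enumerate}
\item[(a)] $b$ forces that $Q(A,B)$ is a Maharam algebra.
\item[(b)] $b$ forces that $Q(A,B)$ is a measure algebra.
\item[(c)] $A$ and $B\res b$ are both measure algebras.
\end{enumerate}
\end{quotthm}

Replacing $B$ by $B\res b$ replaces $C$ by $C\res b$, so we may assume that $b=\1$. Clearly (b) implies (a).

If (c) holds, choose $\alpha$ and $\beta$ additive. Then $\lambda(x)^2\le(\alpha\times\beta)(x)\le2\lambda(x)$ for $x\in A\otimes B$, so $C$ is the product measure algebra. Conditional expectation with respect to $B$ gives a name for a strictly positive countably additive measure on $Q$. Thus (c) implies (b).

For the remaining implication, assume that $B$ forces $\dot\rho$ to be a strictly positive Maharam submeasure on $\dot Q$. For $x\in C$ we write $\dot\rho(x)$ for $\dot\rho(x/\dot G)$, and we put
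\[
\lambda^*(x)=\inf\{\varepsilon>0:\beta(\bv{\dot\rho(x)>\varepsilon})\le\varepsilon\}.
\]
The Boolean values here are taken in $B$. Thus $\lambda^*$ measures the two factors in the order opposite to that of $\lambda$.

\begin{lemma}\label{equiv}
For every sequence $\langle x_n:n\in\omega\rangle$ in $C$, $\lambda(x_n)\to0$ if and only if $\lambda^*(x_n)\to0$.
\end{lemma}

\begin{proof}
By passing to subsequences, it is enough to show that if one of the two sequences of numbers is below $2^{-n}$ then the other tends to $0$.

Let $\lambda(x_n)<2^{-n}$. Then $\limsup x_n=\0$ in $C$, and hence in $Q$. So $B$ forces $\dot\rho(x_n)\to0$. For each $\varepsilon>0$ this gives $\limsup_n\bv{\dot\rho(x_n)>\varepsilon}=\0$, and by (\ref{BC}) we get $\beta(\bv{\dot\rho(x_n)>\varepsilon})\to0$. Hence $\lambda^*(x_n)\to0$.

Let $\lambda^*(x_n)<2^{-n}$. Then $\beta(\bv{\dot\rho(x_n)>2^{-n}})\le2^{-n}$, so $B$ forces that $\dot\rho(x_n)\le2^{-n}$ for all but finitely many $n$. Applying (\ref{BC}) in the extension, $B$ forces that $\limsup x_n$ is zero in $\dot Q$. Therefore $\limsup x_n=\0$ in $C$, and $\lambda(x_n)\to0$.
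\end{proof}

\begin{lemma}\label{second}
$B$ is a measure algebra.
\end{lemma}

\begin{proof}
If not, then by the Kalton--Roberts theorem there is an $\varepsilon>0$ such that $B$ has arbitrarily large finite disjoint families of elements of submeasure greater than $2\varepsilon$.

Let $0<\eta<\varepsilon$. By Lemma \ref{equiv} there is a $\delta>0$ such that $\lambda^*(a)<\eta$ for all $a\in A$ with $\alpha(a)\le\delta$. As $A$ is atomless, it has a partition of unity $a_1,\dots,a_N$ with $\alpha(a_i)\le\delta$. Thus
\[
\beta(\bv{\dot\rho(a_i)>\eta})\le\eta\qquad(i\le N).
\]
Now choose disjoint $c_1,\dots,c_N\in B$ with $\beta(c_i)>2\varepsilon$, and let
\[
b_i=c_i\wedge\bv{\dot\rho(a_i)\le\eta},\qquad x=\bigvee_{i=1}^N(a_i\wedge b_i).
\]
Each $\beta(b_i)$ is greater than $\varepsilon$, so $\lambda(x)\ge\varepsilon$ by (\ref{minmax}).

On the other hand, a generic filter $G$ contains at most one $b_i$. If it contains none then $x/G=\0$. If it contains $b_i$ then $x/G=a_i/G$, and this element has submeasure at most $\eta$. So $B$ forces $\dot\rho(x)\le\eta$, and $\lambda^*(x)\le\eta$. Since $\varepsilon$ is fixed and $\eta$ is arbitrarily small, this contradicts Lemma \ref{equiv}.
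\end{proof}

From now on we take $\beta$ to be a probability measure. This does not change $C$ or $Q$, and Lemma \ref{equiv} holds for the new $\lambda$ and $\lambda^*$.

\begin{lemma}\label{first}
$A$ is a measure algebra.
\end{lemma}

\begin{proof}
If not, there is an $\varepsilon>0$ such that for every $N$ there are disjoint $a_1,\dots,a_N\in A$ with $\alpha(a_i)>\varepsilon$. By Lemma \ref{equiv} there is an $\eta>0$, independent of $N$, such that $\lambda^*(a)>\eta$ whenever $\alpha(a)>\varepsilon$. Thus
\[
\beta(\bv{\dot\rho(a_i)>\eta})>\eta\qquad(i\le N).
\]

For $S\subset\{1,\dots,N\}$ let
\[
d_S=\bv{\{i:\dot\rho(a_i)>\eta\}=S}.
\]
These elements are disjoint, their join is $\1$, and $\sum_S|S|\,\beta(d_S)>\eta N$. Call $S$ \emph{large} if $|S|\ge\eta N/2$, and let $d$ be the join of the $d_S$ with $S$ large. The sum above is at most $N\beta(d)+\eta N/2$, so $\beta(d)>\eta/2$.

Since $B$ is atomless, for each large $S$ we can split $d_S$ into pieces $d_{S,i}$, $i\in S$, of equal measure. Let
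\[
b_i=\bigvee\{d_{S,i}:S\text{ is large and }i\in S\},\qquad x=\bigvee_{i=1}^N(a_i\wedge b_i).
\]
Then $\beta(b_i)\le2/(\eta N)$. Adding the complement of $\bigvee_ia_i$ to the partition, with coefficient $\0$, we get $\lambda(x)\le2/(\eta N)$ from (\ref{minmax}).

The join of the $b_i$ is $d$, and $b_i$ forces $\dot\rho(x)\ge\dot\rho(a_i)>\eta$. Hence $\beta(\bv{\dot\rho(x)>\eta})>\eta/2$, and $\lambda^*(x)\ge\eta/2$. Letting $N\to\infty$ contradicts Lemma \ref{equiv}.
\end{proof}

This completes the proof of the Quotient Theorem.

\begin{proof}[Proof of the Main Theorem]
Let $A$ be an atomless, countably generated Maharam algebra that is not a measure algebra (\cite{Ta}, or Section 5). By Lemma \ref{wd}, $Q=Q(A,B)$ is a countably generated, weakly distributive, complete $ccc$ algebra in $V[G]$. By the Quotient Theorem no nonzero element of $B$ forces it to be a Maharam algebra, so it is not one.

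Now apply the Decomposition Theorem of \cite{BJP} in $V[G]$. It gives a $d\in Q$ such that $Q\res -d$ is a Maharam algebra and every nonempty open set is dense in the order sequential topology of $Q\res d$. Necessarily $d\ne\0$. A Maharam submeasure on $Q\res d$ is continuous in that topology, so it is constant and hence zero. Thus $Q\res d$ is as required.
\end{proof}

\section{Random reals and real-valued measurability}

We begin with two direct consequences of the Main Theorem.

\begin{corollary}\label{fragile}
Let $V[G]\ne V$ be a generic extension by a weakly distributive complete $ccc$ Boolean algebra. Then {\rm(VN)} fails in $V$ or in $V[G]$. Moreover, the P-ideal dichotomy fails in every extension by an atomless Maharam algebra.
\end{corollary}

\begin{proof}
If (VN) holds in $V$ then the algebra is a Maharam algebra. As $V[G]\ne V$, the filter $G$ contains the complement of the join of the atoms, and the Main Theorem applies below that element. The second assertion follows because the dichotomy implies (VN) \cite{BJP}.
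\end{proof}

For measure algebras, the second assertion was known when the algebra is nowhere separable or CH holds. In those cases Hirschorn \cite{H1}, \cite{H3} constructed a destructible gap in the extension.

\begin{corollary}
If ZFC is consistent, then so is the statement that there is no Suslin tree and there is a countably generated counterexample to {\rm(VN)}. This statement is consistent with the negation of CH. It is also consistent with CH, under the hypothesis used in \cite{H2}.
\end{corollary}

\begin{proof}
Laver \cite{L} proved that under $\mathrm{MA}_{\aleph_1}$ no extension by a measure algebra has a Suslin tree. Hirschorn \cite{H2} obtained a model of CH with the same property. Add one random real to either model.
\end{proof}

The next result has no forcing in its statement. It shows that Banach's measure problem, in its strong form, and von Neumann's problem, in the form (VN), cannot both have positive answers.

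\begin{theorem}
If the continuum is real-valued measurable, then there is a countably generated, weakly distributive, complete $ccc$ Boolean algebra that is not a Maharam algebra.
\end{theorem}

\begin{proof}
Let $\kappa=2^{\aleph_0}$. Fix a $\kappa$-additive probability measure on $\mathcal P(\kappa)$ that vanishes on points, and let $(B,\beta)$ be its measure algebra. By Ulam's theorem $B$ is atomless. Let $G$ be generic on $B$. By Solovay \cite{So}, the generic ultrapower gives an elementary embedding of $V$ into a transitive class $M$ that is closed under $\kappa$-sequences from $V[G]$.

Let $A$ be the algebra of Section 5. It is completely generated by the classes of the clopen subsets of a Cantor set $T$. Let $\dot t$ be the name for the generic point of $T$, and for Borel $X\subset T$ write $\alpha(X)$ for $\alpha(\bv{\dot t\in X})$. In $V[G]$ the algebra $Q=Q(A,B)$ is $ccc$ and is generated by the images of the clopen sets. It is therefore isomorphic to $\mathrm{Borel}(T)/I$, where $I$ consists of the Borel sets $X$ such that $Q$ forces $\dot t\notin X$. We shall show that $I\in M$.

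For $E\subset T\times2^\omega$ let $E_t$ and $E^s$ denote the sections of $E$. In $V$, let $\mathcal E$ be the set of pairs $(\sigma,E)$ such that $\sigma$ is a finite Borel measure on $2^\omega$, the set $E\subset T\times2^\omega$ is Borel, and $\sigma(E_t)=0$ for $\alpha$-almost all $t$.

Given $b\in B$ and a $B$-name $\dot s$ for an element of $2^\omega$, let $\sigma_{b,\dot s}(Y)=\beta(b\wedge\bv{\dot s\in Y})$. For every Borel set $E$ we have, computing the Boolean value in $C$,
\[
\lambda\bigl(b\wedge\bv{(\dot t,\dot s)\in E}\bigr)
=\inf\bigl\{\varepsilon>0:\alpha(\{t:\sigma_{b,\dot s}(E_t)>\varepsilon\})\le\varepsilon\bigr\}.
\]
For clopen $E$ this is the definition of $\lambda$. Both sides are submeasures on the Borel sets that tend to $0$ along sequences decreasing to $\emptyset$. So both are continuous along monotone sequences, and the monotone class theorem gives equality for all Borel $E$. In particular,
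\begin{equation}\label{null}
b\wedge\bv{(\dot t,\dot s)\in E}=\0\quad\text{iff}\quad(\sigma_{b,\dot s},E)\in\mathcal E .
\end{equation}

We claim that in $V[G]$ a Borel set $X$ is in $I$ if and only if $X\subset E^s$ for some $(\sigma,E)\in\mathcal E$ and some $s\in2^\omega$ that lies in no $\sigma$-null Borel set coded in $V$.

Suppose that $X\in I$. Using a universal set for the Borel class of $X$, write $X=E^s$, where $E$ is coded in $V$ and $s=\dot s^G$. Some $b\in G$ is disjoint from $\bv{(\dot t,\dot s)\in E}$. By (\ref{null}), $(\sigma_{b,\dot s},E)\in\mathcal E$. As $b\in G$, the real $s$ avoids all $\sigma_{b,\dot s}$-null sets coded in $V$.

Conversely, let $(\sigma,E)$ and $s=\dot s^G$ be as in the claim. The Lebesgue decomposition gives a $\sigma$-null Borel set $Z$ in $V$ outside which $\sigma_{\1,\dot s}$ is absolutely continuous with respect to $\sigma$. Then $b=\bv{\dot s\notin Z}$ belongs to $G$, and $\sigma_{b,\dot s}\ll\sigma$. So $(\sigma_{b,\dot s},E)\in\mathcal E$, and $E^s\in I$ by (\ref{null}). This proves the claim.

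The model $M$ has the same reals as $V[G]$. It also contains the set of codes for members of $\mathcal E$, and the set of codes from $V$ for pairs $(\sigma,Z)$ with $\sigma(Z)=0$, since both are sets of reals of size at most $\kappa$. By the claim, $I\in M$.

So the algebra $\mathrm{Borel}(T)/I$ belongs to $M$, and $M$ contains every countable sequence of its elements. Hence in $M$ it is countably generated, complete, $ccc$ and weakly distributive. A strictly positive Maharam submeasure on it in $M$ would be one in $V[G]$, and the Quotient Theorem excludes this. By elementarity, such an algebra exists in $V$.
\end{proof}

\begin{remarks}
(i) In the Main Theorem, ``Maharam algebra'' cannot be weakened to ``weakly distributive $ccc$ algebra''. Todor\v cevi\'c has shown, relative to a supercompact cardinal, that a Suslin tree can force the P-ideal dichotomy (see \cite{RT}).

(ii) Taking $A$ to be the measure algebra of $[0,1]$ in the Quotient Theorem gives a characterization: an atomless Maharam algebra $B$ is a measure algebra if and only if it forces that $Q(A,B)$ is a Maharam algebra.

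(iii) We do not know whether every atomless Suslin $ccc$ forcing adds a counterexample to (VN). We also do not know whether a real-valued measurable cardinal strictly below the continuum refutes (VN).
\end{remarks}

\section{An example}

When $B$ is a measure algebra, the Main Theorem needs a Maharam algebra $A$ that is not a measure algebra. Its existence is Talagrand's theorem \cite{Ta}, and we give a short proof here.

Thin sets and the way of ordering them are due to Roberts \cite{R}, and thinness relative to a submeasure is due to Farah \cite{Fa}. The downward recursion followed by an ultrafilter limit is from \cite{Ta}. What we change is that a thin set is allowed, at each of finitely many thresholds, one of two alternatives. This makes exhaustivity almost immediate.

Define integers by
\[
r_0=2,\quad r_{j+1}=2r_j^2,\qquad C_1=1,\quad M_k=2^kC_k,\quad C_{k+1}=r_{M_k}C_k .
\]
Let $T_k$ be the set of $M_k$-element subsets of $\{1,\dots,2M_k\}$, and let $T=\prod_{k\ge1}T_k$. Let $\mathcal B_m$ be the finite algebra of subsets of $T$ that depend on the first $m$ coordinates. For $1\le u\le2M_k$ put
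\[
D_{k,u}=\{t\in T:u\notin t_k\}.
\]
For each $k$, every point of $T$ lies in exactly half of the sets $D_{k,u}$.

Fix $p\ge2$. We define submeasures $\varphi^p_p\ge\varphi^p_{p-1}\ge\dots\ge\varphi^p_1$ on the clopen subsets of $T$. Let $\varphi^p_p(X)=C_p$ for every nonempty $X$.

Suppose that $k<p$ and that $\varphi=\varphi^p_{k+1}$ has been defined. Call a clopen set $X$ \emph{$(m,n)$-thin} for $\varphi$ if for every $Y\in\mathcal B_m$ and every positive integer $\theta\le C_{k+1}$, at least one of the following holds:
\begin{enumerate}
\item[(a)] $\varphi(Y\cap X)\le\theta$;
\item[(b)] there is an $H\in\mathcal B_n$ with $H\subset Y-X$ and $\varphi(H)\ge\theta$.
\end{enumerate}
Call $X$ \emph{thin} for $\varphi$ if there are $k\le m_0<m_1<\dots<m_{M_k}$ such that $X$ is $(m_{i-1},m_i)$-thin for $1\le i\le M_k$. Define
\[
\varphi^p_k(X)=\inf\Bigl\{n2^{-k}+\varphi\bigl(X-(X_1\cup\dots\cup X_n)\bigr)\Bigr\},
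\]
where $n\ge0$ and each $X_i$ is either thin for $\varphi$ or one of the sets $D_{k,u}$. This is a submeasure.

\begin{lemma}\label{lower}
If $1\le k\le p$ and $P$ is an atom of $\mathcal B_{k-1}$, then $\varphi^p_k(P)\ge C_k$.
\end{lemma}

\begin{proof}
We use downward induction on $k$; the case $k=p$ is clear. Let $k<p$ and $\varphi=\varphi^p_{k+1}$, and suppose that
\[
n2^{-k}+\varphi\bigl(P-(X_1\cup\dots\cup X_n)\bigr)<C_k .
\]
Then $n<M_k$. So some atom $Y_0\subset P$ of $\mathcal B_k$ misses all those $X_i$ that have the form $D_{k,u}$. By the induction hypothesis, $\varphi(Y_0)\ge C_{k+1}$.

Let $X_1,\dots,X_l$ be the remaining sets, and let $m^i_0<m^i_1<\cdots$ witness that $X_i$ is thin. Reorder them so that $X_1$ has the least $m_1$, then $X_2$ has the least $m_2$ among the rest, and so on. Thus $m^i_i\le m^{i+1}_i$ for $1\le i<l$.

For $i\le l$ we find sets $Y_i$ and positive integers $e_i$ such that $Y_i\in\mathcal B_{m^i_i}$ for $i\ge1$, and
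\[
\varphi\bigl(Y_i-(X_{i+1}\cup\dots\cup X_l)\bigr)\le e_i,\qquad
r_{l-i}\,e_i\le\min(\varphi(Y_i),C_{k+1}).
\]
These inequalities hold for $i=0$ with $e_0=C_k$.

Given $Y_{i-1}$ and $e_{i-1}$, note that $Y_{i-1}\in\mathcal B_{m^i_{i-1}}$. Apply the $(m^i_{i-1},m^i_i)$-thinness of $X_i$ to $Y_{i-1}$ and $\theta=r_{l-i}e_{i-1}$, which is at most $C_{k+1}$.

In case (a), let $Y_i=Y_{i-1}$ and $e_i=2\theta$. Then $e_i\ge e_{i-1}+\theta$, which gives the first inequality, and $r_{l-i}e_i=r_{l-i+1}e_{i-1}$, which gives the second.

In case (b), let $Y_i=H$ and $e_i=e_{i-1}$. The first inequality holds because $H\subset Y_{i-1}-X_i$, and the second because $r_{l-i}e_i=\theta\le\varphi(H)$.

At $i=l$ we obtain $2e_l\le\varphi(Y_l)\le e_l$, a contradiction.
\end{proof}

Fix a nonprincipal ultrafilter $U$ on $\omega$, and put $\nu(X)=\lim_{p\to U}\varphi^p_1(X)$. The sets $D_{1,u}$ cover $T$, so $\nu$ is finite. It is a submeasure with $\nu(D_{k,u})\le2^{-k}$, and $\nu(T)\ge1$ by Lemma \ref{lower}.

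\begin{lemma}
$\nu$ is exhaustive.
\end{lemma}

\begin{proof}
Let $\langle E_i:i\in\omega\rangle$ be a disjoint sequence of clopen sets, and fix $k$ and $m$. Consider one of the finitely many pairs $(Y,\theta)$ with $Y\in\mathcal B_m$ and $1\le\theta\le C_{k+1}$. There are two possibilities.

If for every $i$ we have $\varphi^p_{k+1}(Y\cap E_i)\le\theta$ for $U$-almost all $p$, then each $E_i$ satisfies (a) for $U$-almost all $p$.

Otherwise there is a $q$ such that $\varphi^p_{k+1}(Y\cap E_q)>\theta$ for $U$-almost all $p$. For these $p$ and every $i>q$, the set $H=Y\cap E_q$ is contained in $Y-E_i$ and has submeasure at least $\theta$.

Choose $n>m$ so that $\mathcal B_n$ contains the finitely many sets $H$ obtained in this way. Then for all sufficiently large $i$, the set $E_i$ is $(m,n)$-thin for $\varphi^p_{k+1}$ for $U$-almost all $p$.

Repeat this $M_k$ times, beginning with $m=k$. For all sufficiently large $i$, the set $E_i$ is then thin for $\varphi^p_{k+1}$ for $U$-almost all $p$. For such $i$ and $p$ we have $\varphi^p_1(E_i)\le\varphi^p_k(E_i)\le2^{-k}$, so $\nu(E_i)\le2^{-k}$.
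\end{proof}

Let $A$ be the metric completion of the algebra of clopen sets modulo $\nu$-null sets, with the submeasure $\alpha=\nu/\nu(T)$. It is a countably generated Maharam algebra.

Let $\mu$ be a finite countably additive measure on $A$. By (\ref{BC}), $\max_u\mu(D_{k,u})\to0$ as $k\to\infty$. But for each $k$ the average of $\mu(D_{k,u})$ over $u$ is $\mu(\1)/2$. Hence $\mu=0$. So $A$ is not a measure algebra. It is also atomless, since an atom would give a nonzero two-valued measure.

\end{document}
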